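\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ve}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Roots of quartic congruences]{Roots of quartic congruences to prime and almost prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duke, Friedlander and Iwaniec, and T\'oth, proved that the roots of an irreducible quadratic polynomial are equidistributed to prime moduli. The same is conjectured in every higher degree. In this paper we treat quartic polynomials with Galois group $A_4$ or $S_4$. We prove that their Weyl sums have level of distribution $2/5$ with a power saving, and that their roots are equidistributed to the moduli $m\le x$ with no prime factor below $x^{1/4-\ve}$. Furthermore, every limit measure of the roots to prime moduli is absolutely continuous, with density less than $1.87$.
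\end{abstract}
\maketitle

\section{Introduction}
The roots of a fixed polynomial congruence are expected to behave like random residues as the modulus varies. For an irreducible $f\in\Z[X]$ of degree at least two, their distribution is governed by the Weyl sums
$$\rho_h(m)=\sum_{\substack{\nu\ (\mathrm{mod}\ m)\\ f(\nu)\equiv0\ (\mathrm{mod}\ m)}}e\Big(\frac{h\nu}{m}\Big),\qquad e(x)=e^{2\pi ix}.$$
Hooley \cite{Ho1} saved a power of $\log x$ in $\sum_{m\le x}\rho_h(m)$ for $h\neq0$, and deduced that the fractions $\nu/m$ are equidistributed modulo one. Kowalski and Soundararajan \cite{KS}, motivated by a question of Hrushovski \cite{Hr}, extended this to the joint distribution of the powers of $\nu$. These arguments need moduli with many prime factors. Equidistribution to prime moduli is conjectured in all degrees (see \cite{Hr,Ki,KS}). For quadratic $f$ it was proved by Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To}, from power-saving bounds for $\sum_{m\le M}\rho_h(dm)$ with $d$ large.

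In higher degree, most work on these sums has been directed at the largest prime factor of $f(n)$. Hooley \cite{Ho2} related cubic Weyl sums to short Kloosterman sums; see Welsh \cite{We} for parametrizations of the roots in general. Heath-Brown \cite{HB1} estimated the short sums for $X^3+2$ by the $q$-analogue of van der Corput's method, after restricting to special moduli for which an auxiliary form factors well. Ermoshin \cite{Er} has recently treated general cubics, and Dartyge and Maynard \cite{DM} have treated cyclic and dihedral quartics. Special moduli are enough for that problem, but a sieve for prime moduli requires sums over all the multiples of $d$.

We obtain such estimates for the generic quartic. Throughout, $f\in\Z[X]$ is irreducible of degree four with Galois group $A_4$ or $S_4$. Let $\theta$ be a root, and let $K=\Q(\theta)$ have ring of integers $\OO$ and discriminant $d_K$. We fix an integral basis and write $u_1,\dots,u_4$ for the conjugates of $u\in K$. The relevant auxiliary form is the rational integer
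\begin{equation}\label{q}
q(u,v)=\Big|\sqrt{d_K}\prod_{i<j}(u_iv_j-u_jv_i)\Big|,\qquad u,v\in\OO .
\end{equation}
Our first result constructs a nearly dense set of pairs for which it has only small prime factors.

\begin{thm}\label{planes}
Let $r\ge4$ be an integer, let $0<\ve\le1/2$, and let $y$ be sufficiently large. There are a positive integer $c_0\le y^\ve$ and a set $\PP$ of at least $y^{8r-\ve}$ pairs $(u,v)\in\OO^2$, with coordinates bounded by $y^{r+\ve}$, such that the numbers $q(u,v)/c_0$ are distinct and each is a product of $12r$ distinct primes in $(y,2y]$.
\end{thm}

We use these pairs to bound the Weyl sums. In terms of $x=dM$, the range below is $d\le x^{2/5-\ve}$.

\begin{thm}\label{level}
For every $\ve>0$ there is an $\eta>0$ such that
$$\sum_{m\le M}\rho_h(dm)\ll_{f,\ve}M^{1-\eta}$$
for all squarefree $d\le M^{2/3-\ve}$ and all integers $h$ with $1\le|h|\le dM^{1/4}$.
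\end{thm}

To a root $\nu$ modulo $m$ we attach the point
$$\mathbf x(\nu,m)=(\nu/m,\ \nu^2/m,\ \nu^3/m)\in(\R/\Z)^3 .$$
By the prime ideal theorem, the number of roots to prime moduli $p\le x$ is asymptotic to $\pi(x)$.

\begin{thm}\label{primes}
The following statements hold.
\begin{enumerate}
\item[(i)] Let $0<\gamma<1/4$. The points $\mathbf x(\nu,m)$, where $m\le x$ has no prime factor below $x^\gamma$, become equidistributed as $x\to\infty$.
\item[(ii)] For every continuous function $\phi\ge0$ on $(\R/\Z)^3$,
$$\limsup_{x\to\infty}\frac1{\pi(x)}\sum_{p\le x}\ \sum_{f(\nu)\equiv0\ (\mathrm{mod}\ p)}\phi(\mathbf x(\nu,p))\le1.863\int\phi .$$
\end{enumerate}
\end{thm}

The equidistribution conjecture is equivalent to (ii) with the constant $1$, and we do not prove it. What (ii) establishes is that every limit measure is absolutely continuous. Its constant is also below the value $2$ at which the parity problem stops a classical upper bound sieve. It follows that, for large $x$, each of the intervals $(0,p/2)$ and $(p/2,p)$ contains more than $6\%$ of the roots. Applying this to $f(2X)$, we see that more than $6\%$ of the roots $0\le\nu<p$ are even and more than $6\%$ are odd.

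The proof of Theorem \ref{level} rests on two observations. First, a sum over all ideals can be recovered from almost any line $tu+sv$ in $\OO$. We may therefore keep only the lines for which $q(u,v)$ factors well, without losing any moduli. Second, the part of the phase that belongs to $d$ can be removed by comparing lines on which it has the same three poles modulo $d$. There are about $M^2$ lines and at most $d^3$ sets of poles, which explains the exponent $2/3$.

The paper is arranged in the following way. Section 2 treats averages along lines and contains the proof of Theorem \ref{planes}. Section 3 estimates the exponential sums on the lines so obtained. Theorems \ref{level} and \ref{primes} are proved in Sections 4 and 5.

\section{Lines and smooth values}
We write $\E$ for an average over a finite set, $N$ for the absolute norm, and $\BB(Z)$ for the set of points of $\Z^n$ with coordinates in $[-Z,Z]$. The ring of integers of a field of degree $n$ is identified with $\Z^n$. Implied constants may depend on $f$ and on fixed parameters such as $r$ and $\ve$. We often use the divisor bound and Nagell's bound $\rho_0(m)\ll4^{\omega(m)}$.

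Two lattice point counts will be needed. An ideal $\fa$ has a basis of vectors of length $O(N\fa^{1/n})$. Hence, for an integer $a\ge1$ and $Z\ge N\fa^{1/n}$,
\begin{equation}\label{count}
\E_{w\in\BB(Z)}\one[\alpha+aw\in\fa]=\one[\alpha\in(\fa,a)]\,\frac{N(\fa,a)}{N\fa}\Big(1+O\Big(\frac{N\fa^{1/n}}Z\Big)\Big).
\end{equation}
Next, the number of reduced bases $u,v$ of rank two sublattices of $\Z^n$ with $|u\wedge v|\le H$ and $|u|\le\min(|v|,U)$ is
\begin{equation}\label{skew}
O(H^{n-1}U^2),
\end{equation}
because, given $u$, the vector $v$ lies in a cylinder of height $O(|u|)$ and radius $O(H/|u|)$.

The following lemma is an integral version of the familiar fact that the points of a random line over a finite field are pairwise independent.

\begin{lem}\label{sample}
Let $n\le4$, $Q\ge3$, $Q^3\le S\le B^{1/4}$ and $L=BS$. Let $g$ be bounded by $1$ on $\BB(4L)$, and suppose that
\begin{equation}\label{hyp}
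\Big|\E_{w\in\BB(LQ^{-13})}g(\alpha+aw)\Big|\le Q^{-9}\qquad(\alpha\in\BB(3L),\ 1\le a\le Q).
\end{equation}
Then, for any weights $|b(s,t)|\le1$,
$$\E_{1\le s\le S}\ \E_{u,v\in\BB(B)}\Big|\E_{1\le t\le S}b(s,t)g(tu+sv)\Big|^2\ll S^{o(1)}Q^{-1/10}.$$
\end{lem}

\begin{proof}
Put $Z=B/(SQ)$ and $g_k(\alpha)=\E_{w\in\BB(Z)}g(\alpha+kw)$. We first show that
\begin{equation}\label{var}
\E_{1\le k\le S^2}\ \E_{\alpha\in\BB(2L)}|g_k(\alpha)|^2\ll Q^{-1}.
\end{equation}
Let $\hat g(\xi)=\sum_{\alpha\in\BB(3L)}g(\alpha)e(\xi\cdot\alpha)$, and let $\|\xi\|$ be the distance to $\Z^n$ in the maximum norm. By Plancherel's formula, the left side of \eqref{var} is
$$\ll L^{-n}\int_{(\R/\Z)^n}|\hat g(\xi)|^2\,\E_k\min\big(1,(Z\|k\xi\|)^{-2}\big)\,d\xi .$$
Let $\mathcal K(\xi)$ be the set of $k\le S^2$ with $\|k\xi\|\le Q/Z$. The $\xi$ with $|\mathcal K(\xi)|\le S^2/Q$ contribute $O(1/Q)$.

Since $2S^2Q/Z<1$, all $k\in\mathcal K(\xi)$ give the same rational approximation to $\xi$, and they are multiples of its denominator $a$. So if $|\mathcal K(\xi)|>S^2/Q$, then $a\le Q$ and $\xi$ is within $Q^2/(ZS^2)=Q^3/L$ of that approximation. Such $\xi$ form a set of measure $O(Q^{17}L^{-n})$. For them we shift $\alpha$ by $aw$ in $\hat g(\xi)$ and average over $w\in\BB(LQ^{-13})$. As $e(\xi\cdot aw)=1+O(Q^{-9})$, the hypothesis gives $\hat g(\xi)\ll L^nQ^{-9}$. This proves \eqref{var}.

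Now expand the square in the lemma, with variables $t,t'$. Replacing $(u,v)$ by $(u+sw,v-t'w)$, where $w\in\BB(Z)$, changes the average by $O(1/Q)$. It fixes $t'u+sv$ and adds $s(t-t')w$ to $tu+sv$. The quantity to be estimated is thus at most
$$\E_{s,t,t'}\ \E_{u,v}\one[t\ne t']\,|g_{s|t-t'|}(tu+sv)|+O(1/Q).$$
Let $R=Q^{1/10}$. Apart from a proportion $O(1/R)$ of the pairs $(s,t)$, we have $\max(s,t)/\gcd(s,t)\ge S/R$. In that case $tu+sv$ takes each value with probability $O(R^n/L^n)$. Moreover $s|t-t'|$ takes each positive value with probability at most $S^{-2+o(1)}$. By \eqref{var} and Cauchy's inequality, the total is $\ll R^{-1}+S^{o(1)}R^4Q^{-1/2}$.
\end{proof}

We turn to Theorem \ref{planes}, and begin by expressing $q(u,v)$ as a norm. Let $\vartheta\in\OO$ generate $K$, and put $\sqrt D=\prod_{i<j}(\vartheta_i-\vartheta_j)$. In the splitting field, let $K_6$ be the fixed field of the stabilizer of $\{1,2\}$, and let $K_3\subset K_6$ be that of the partition $\{\{1,2\},\{3,4\}\}$. Our assumption on the Galois group implies that their degrees are $6$ and $3$.

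The forms $\lambda_{ij}=u_iv_j-u_jv_i$ are linear in $u\wedge v$, and they are all conjugate up to sign. Hence
$$\omega=\lambda_{12}/(\vartheta_1-\vartheta_2)$$
defines a $\Q$-linear isomorphism $\bigwedge^2K\to K_6$. Put $\delta=\sqrt D(\vartheta_1-\vartheta_2)(\vartheta_3-\vartheta_4)$, which lies in the ring of integers $\OO_3$ of $K_3$. With $\mu=N_{K_6/K_3}\,\omega$ we have
$$\operatorname{Tr}_{K_3/\Q}(\delta\mu)=\sqrt D\,(\lambda_{12}\lambda_{34}-\lambda_{13}\lambda_{24}+\lambda_{14}\lambda_{23}).$$
By the Pl\"ucker relation, $\omega$ comes from a decomposable element $u\wedge v$ exactly when $\operatorname{Tr}(\delta\mu)=0$, and then
\begin{equation}\label{qnorm}
q(u,v)=|d_KD|^{1/2}\,|N\mu| .
\end{equation}
The pair $(\vartheta,1)$ shows that $\operatorname{Tr}\delta=0$.

Let $\Delta_0=8|N(\delta)d_{K_6}|$. Call an element of $\OO_3$ \emph{primary} if it is totally positive and congruent to $1$ modulo $\Delta_0$. The words split and inert will refer to $K_6/K_3$. By Hilbert reciprocity, a primary element has an even number of inert prime factors, counted with multiplicity. If it has none, it is a norm from $K_6$ by Hasse's theorem. Let $\mathcal G$ be the set of degree one primes of $K_3$ with a primary generator. They are split, and they have positive density.

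We look for $\mu$ in the form $\alpha\beta$ with $\operatorname{Tr}(\delta\alpha\beta)=0$. This is the bilinear structure used by Heath-Brown \cite{HB2} for $x^3+2y^3$. The inert primes will be removed with Iwaniec's half-dimensional sieve \cite{Iw}.

\begin{proof}[Proof of Theorem \ref{planes}]
Put
$$k=4r-1,\qquad C=y^{\ve/5},\qquad S=yC^{1/3},\qquad B=y^{k/3}(\log y)^{k+2},\qquad L=BS.$$

\emph{The choice of $\beta$.} For each product of $2k$ primes of $\mathcal G$ with distinct norms in $(y,3y/2]$, choose a primary generator $\beta$ whose conjugates have size $\asymp y^{2k/3}$. There are $\gg(y/\log y)^{2k}$ of these. The lattices
$$\Lambda_\beta=\{\alpha\in\OO_3:\operatorname{Tr}(\delta\alpha\beta)=0\}$$
are distinct, of rank two, and of determinant $O(y^{2k/3})$. By \eqref{skew}, at least half of them have a reduced basis $u,v$ with $|v|\ge|u|\ge y^{k/3}(\log y)^{-k-1}$, and then $u,v\in\BB(B)$.

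The lattice $\Lambda_\beta$ contains the primary element $N(\beta)/\beta$, whose conjugates have comparable sizes. Choose the signs of $u,v$ so that this element has nonnegative coordinates. Cut $[1,S]^2$ into squares of side about $S/(\log y)^A$, with $A$ a large constant. Then there are a square and a residue class modulo $\Delta_0$ on whose intersection $tu+sv$ is primary. There are only $y^{o(1)}$ choices, so one choice serves $B^6y^{-o(1)}$ of the $\beta$. We keep these $\beta$, and let $b(s,t)$ be the indicator function of the coprime pairs in the intersection.

\emph{The sieve.} Let $z=C^{3/5}$. Suppose that $p<z$, $p\nmid\Delta_0$ and $\gcd(s,t)=1$, and put $\alpha=tu+sv$. Then $\alpha\notin p\OO_3$. Nor is $\alpha$ divisible by a divisor of $p\OO_3$ of norm $p^2$, for then $\delta\alpha\beta$ would be nonzero in just one factor $\F_p$ of $\OO_3/p\OO_3$, and its trace could not vanish. So at most one prime above $p$ divides $\alpha$, and it has degree one. Each degree one prime does so for exactly one value of $(s:t)\in\mathbb P^1(\F_p)$, since $N(\beta)/\beta$ is prime to $p$.

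Let $i(p)$ be the number of inert primes of degree one above $p$, with $i(p)=0$ if $p\mid\Delta_0$. For squarefree $l$ composed of primes below $z$, the number of pairs counted by $b$ for which $\alpha$ has an inert factor above every $p\mid l$ is
$$X\prod_{p\mid l}\frac{i(p)}{p+1}+O(S(ly)^{o(1)}),\qquad X=S^2y^{-o(1)} .$$
Since $i(p)$ has mean $1/2$, this is a sieve problem of dimension $1/2$. The sifting limit in that dimension is $1$; see \cite{Iw} or \cite[Chapter 11]{FI}. Thus there are lower bound sieve weights $|\kappa_l|\le1$, of level $z^{4/3}=C^{4/5}$, whose main term is $\gg X(\log z)^{-1/2}$. Put
$$\sigma(\alpha)=\sum_{\fl\mid\alpha}\kappa_{N\fl},$$
where $\fl$ runs over products of inert degree one primes with distinct norms below $z$ not dividing $\Delta_0$. Then
\begin{equation}\label{half}
\E_{s,t}b(s,t)\sigma(tu+sv)\ge y^{-o(1)} .
\end{equation}
On the support of $b$ we have $\sigma(\alpha)\le1$, and $\sigma(\alpha)\le0$ if $\alpha$ has an inert factor above a prime $p<z$.

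\emph{A large smooth divisor of $\alpha$.} Let $\mathcal D$ be the set of products of $k+3$ primes of $\mathcal G$ with distinct norms in $(3y/2,2y]$. Put
$$H(\alpha)=\#\{\fd\in\mathcal D:\fd\mid\alpha\},\qquad \bar H=\sum_{\fd\in\mathcal D}\frac1{N\fd}=y^{-o(1)} .$$
Let $g=(H-\bar H)\sigma$ away from $0$, and $g(0)=0$. Then $|g|\le y^{o(1)}$ on $\BB(4L)$.

Take $Q=C^{1/400}$. Each $\fd$ is prime to $\fl$ and to every $a\le Q$, and $N(\fd\fl)^{1/3}\ll LC^{-1/15}$. When we apply \eqref{count} to $\fd\fl$ and to $\fl$, the main terms cancel. The average in \eqref{hyp} is therefore $\ll y^{o(1)}Q^{16}C^{-1/15}\ll Q^{-10}$; the change at $0$ is within this error. So Lemma \ref{sample} applies to $g$, after division by a factor $y^{o(1)}$.

Our bases have density $y^{-o(1)}$ in $\BB(B)^2$, while the lemma saves a power of $y$. For at least half of them, \eqref{half} thus gives
$$\E_{s,t}b(s,t)H(tu+sv)\sigma(tu+sv)\ge y^{-o(1)} .$$
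If a term here is positive, then $(\alpha)=\fd\fc$ with $N\fc\le C^{1+o(1)}<z^2$, and every inert factor of $\fc$ has norm at least $z$. There is at most one such factor, hence none, since $\alpha$ is primary.

As $H\ll1$, we have found at least $B^6S^2y^{-o(1)}\ge y^{8r}$ pairs $(\alpha,\beta)$ with the following properties. The product $\mu=\alpha\beta$ is a norm from $K_6$, it satisfies $\operatorname{Tr}(\delta\mu)=0$, and $N\mu/N\fc$ is a product of $3k+3=12r$ distinct primes in $(y,2y]$. Each value of $N\mu$ comes from $y^{o(1)}$ pairs. After fixing $N\fc$, we are left with at least $y^{8r}C^{-2}$ elements $\mu$ of distinct norms. Their conjugates are at most $y^{4r}C$.

\emph{Return to $K$.} Write $\mu=\omega\bar\omega$, where the bar is conjugation over $K_3$. The ideal $(\omega)$ is an integral ideal times an ideal of the form $\fb/\bar\fb$. Multiplying $\omega$ by an element of relative norm one, we may take $\fb$ from a fixed set of class representatives, so that $\omega$ has bounded denominator. Multiplying by a unit of relative norm one, we may also arrange that $|\omega|\asymp|\bar\omega|$ in every embedding.

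A fixed integer multiple of $\omega$ then corresponds to $u\wedge v$ for a reduced pair $u,v\in\OO$ with $|u\wedge v|\le y^{2r}C$. By \eqref{skew}, only $O(y^{8r}C^{-3})$ of these pairs have $|u|\le y^rC^{-3}$. The others satisfy $|u|\le|v|\ll y^rC^4$. The theorem now follows from \eqref{qnorm}, with $c_0$ a fixed multiple of $N\fc$.
\end{proof}

\section{Exponential sums along lines}
In this section $S=y^{12}$. We begin with a form of the $q$-analogue of van der Corput's method (compare \cite{GR,HB1}, and \cite{FKM} for the complete sums).

\begin{lem}\label{vdc}
Let $p\in(y,2y]$ be prime and $p\nmid b$. Let $\Phi$ have period $p$, and suppose that $\Phi(t)=e(b\,\overline{(t-t_0)}/p)$ outside at most four residue classes, the bar denoting the inverse modulo $p$. Let $g_1,\dots,g_k$ have periods $q_j\le y^{10}$ prime to $p$. If all these functions are bounded by $1$, then for every interval $I\subset[1,S]$,
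$$\frac1S\sum_{t\in I}\Phi(t)g_1(t)\cdots g_k(t)\ll_k y^{-2^{-k-1}} .$$
\end{lem}

\begin{proof}
Replace $t$ by $t+\sum_jq_jx_j$ and average over $0\le x_j<p$. The error is $O_k(1/y)$. The factor $g_j$ does not depend on $x_j$, and $q_jx_j$ is uniform modulo $p$. After $k$ applications of Cauchy's inequality, the $2^k$-th power of the absolute value of the average over the $x_j$ is at most
$$\E_{\mathbf h\in\F_p^k}\ \E_{x\in\F_p}\prod_{\mathbf a\in\{0,1\}^k}\mathcal C^{|\mathbf a|}\Phi(x+\mathbf a\cdot\mathbf h),$$
where $\mathcal C$ is complex conjugation. For all but a proportion $O_k(1/p)$ of the $\mathbf h$, the numbers $\mathbf a\cdot\mathbf h$ are distinct. The phase is then a rational function of $x$ with $2^k$ simple poles, and Weil's bound gives $O_k(p^{-1/2})$.
\end{proof}

The next lemma removes a factor about which we know only that it is a character evaluated along a common sequence. It combines a high moment with the tensor power trick.

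\begin{lem}\label{remove}
Let $X$ be a map from a finite set $\mathcal T$ to a finite abelian group $\Gamma$. For $1\le i\le J$, let $\chi_i$ be a character of $\Gamma$ and let $\Psi_i$ be a function on $\mathcal T$ bounded by $1$. Suppose that
$$\big|\E_t\Psi_{i_1}(t)\cdots\Psi_{i_k}(t)\overline{\Psi_{i_{k+1}}(t)\cdots\Psi_{i_{2k}}(t)}\big|\le\tau$$
whenever some index occurs exactly once among $i_1,\dots,i_{2k}$. Then for every $j\ge1$,
$$\min_i\big|\E_t\chi_i(X(t))\Psi_i(t)\big|^{2jk}\ll_k|\Gamma|\,(\tau^j+J^{-k}).$$
\end{lem}

\begin{proof}
Let $\Theta=\min_i|\E_t\chi_i(X(t))\Psi_i(t)|$. For suitable $|c_i|=1$,
$$\Theta^j\le\E_{t_1,\dots,t_j}\Big|\E_ic_i\,\chi_i\big(X(t_1)+\dots+X(t_j)\big)\Psi_i(t_1)\cdots\Psi_i(t_j)\Big| .$$
By H\"older's inequality and positivity,
$$\Theta^{2jk}\le\sum_{x\in\Gamma}\ \E_{t_1,\dots,t_j}\Big|\E_ic_i\,\chi_i(x)\Psi_i(t_1)\cdots\Psi_i(t_j)\Big|^{2k}.$$
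Expand the power. A tuple in which some index occurs exactly once contributes at most $\tau^j$. The other tuples form a proportion $O_k(J^{-k})$.
\end{proof}

Fix $r\ge48$ and $0<\ve_1\le1/100$. Let $c_0$ and $\PP$ be given by Theorem \ref{planes} with $\ve=\ve_1$, and put $B=y^{r+\ve_1}$. Let $\mathcal S$ be the set of products of twelve distinct primes in $(y/2,y]$. A \emph{line} is a triple $\ell=(u,v,s)\in\PP\times\mathcal S$, and we write
$$\ell(t)=tu+sv,\qquad G(t)=N_{K/\Q}(\ell(t)),\qquad n=q(u,v)/c_0 .$$

Let $\Delta$ be the absolute value of the product of $c_0$ with the leading coefficient and the discriminant of $f$. Call an ideal $\fa$ \emph{cyclic} if $\OO/\fa$ is a cyclic group. For $(m,\Delta)=1$, the congruence $\nu\equiv\theta\pmod\fa$ matches the roots $\nu$ modulo $m$ with the cyclic ideals of norm $m$.

Given $h$, $d$ and a root $\nu_0$ modulo $d$, define
\begin{equation}\label{F}
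F(\fa)=e\Big(\frac{h\nu}{dm}\Big),\qquad\nu\equiv\theta\ (\mathrm{mod}\ \fa),\quad\nu\equiv\nu_0\ (\mathrm{mod}\ d),
\end{equation}
if $\fa$ is an integral cyclic ideal whose norm $m$ is prime to $d\Delta$. For all other fractional ideals put $F(\fa)=0$.

\begin{prop}\label{line}
There is an $\eta_0\in(0,1/2]$, depending only on $r$, with the following property. Let $d=d'd''$, where $d'$ is squarefree, $d'^3\le y^{8r-3}$ and $d''\le y^{1/2}$. Let $M_1\le M_2\le y^{6r}$ and $1\le|h|\le dM_1/y^2$. Then, for every integral ideal $\fc$ of norm $c\le y^{1/2}$,
$$\E_\ell\Big|\E_{1\le t\le S}F\big(\ell(t)\fc^{-1}\big)\,\one\big[M_1<|G(t)|/c\le M_2\big]\Big|\ll y^{-\eta_0}.$$
\end{prop}

\begin{proof}
Let $d_1$ be the product of the primes $p>2y$ dividing $d$. Call $\ell$ \emph{regular} if $ns$ is prime to $dhN(u)$ and $d_1$ is prime to $N(u)$. Modulo a prime $p\nmid d_K$, the polynomials $N(u)$ and $\pm q(u,v)$ are nonzero and coprime, so they have $O(p^6)$ common zeros in $\F_p^8$. Also $dh$ and $N(u)$ have $O(1)$ prime factors above $y/2$. Since $|\PP|\gg B^8y^{-9\ve_1}$, the irregular lines form a proportion $O(y^{-1/2})$. We discard them.

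\emph{The phase.} Let $\xi_i=-sv_i/u_i$ be the roots of $G$. The polynomial
$$T(t)=\sum_i\theta_i\prod_{j\ne i}\frac{t-\xi_j}{\xi_i-\xi_j}=\sum_i\theta_i\prod_{j\ne i}\frac{u_i(tu_j+sv_j)}{s(u_iv_j-u_jv_i)}$$
has rational coefficients, and $T(\xi_i)=\theta_i$. Put $q_1=\Delta s^3q(u,v)$. The second expression shows that $q_1T\in\Z[t]$. Replacing $\theta_i$ there by $\theta_i-\theta_1$ shows that $q_1(T(t)-\theta)\in\ell(t)\OO$ for $t\in\Z$. It also gives $T(t)\ll B^{12}/q(u,v)\le y$ for $1\le t\le S$.

Suppose that $\fa=\ell(t)\fc^{-1}$ is integral, with norm $m>M_1$ prime to $dq_1$. Then $\theta\equiv T(t)\pmod\fa$. So $\fa$ is cyclic, and $\nu\equiv T(t)\pmod m$ in \eqref{F}. For $x\in\Q$ write $e(x)=\prod_pe_p(x)$, where $e_p(x)$ is $e$ of the $p$-adic fractional part of $x$. Applying this to $h(\nu-T(t))/(dm)$, we find
$$F(\fa)=e\Big(\frac{hT(t)}{dm}\Big)\prod_{p\mid dq_1}e_p\Big(\frac{h(\nu_0-T(t))}{dm}\Big).$$
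The first factor is $1+O(1/y)$.

The range of $t$ splits into $O(1)$ intervals on which $m=\pm G(t)/c$ with a fixed sign. On such an interval put
$$\Phi_p(t)=e_p\Big(\pm\frac{hc\,(\nu_0-T(t))}{d\,G(t)}\Big)$$
if $G(t)/c$ is a $p$-adic unit, and $\Phi_p(t)=0$ otherwise. For $p\mid dq_1$, the $p$-part of $cdq_1$ is a period of $\Phi_p$. By regularity, only a proportion $O(1/y)$ of the $t$ have $(G(t),ns)>1$. It therefore suffices to bound
\begin{equation}\label{model}
\E_{t\le S}\Psi_\ell(t)\prod_{p\mid d_1}\Phi_p(t),\qquad\Psi_\ell(t)=\one[t\in I_\ell]\,\one[\fc\mid\ell(t)]\prod_{p\mid dq_1,\ p\le2y}\Phi_p(t),
\end{equation}
for one interval $I_\ell$ and one sign on each line. Each periodic factor of $\Psi_\ell$ has period at most $y^5$, and the product of these periods is $y^{O_r(1)}$.

\emph{The primes dividing $n$.} Let $p\mid n$, and work in an unramified extension of $\Q_p$ that splits $f$. The $\xi_i$ are integral, and $\prod_{i<j}(\xi_i-\xi_j)$ has valuation one. So one difference, say $\xi_1-\xi_2$, has valuation one, and the others are units. From $T(t)/G(t)=\sum_i\theta_i/(G'(\xi_i)(t-\xi_i))$ we get, for $p\nmid G(t)$,
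$$\frac{pT(t)}{G(t)}\equiv\frac p{\xi_1-\xi_2}\cdot\frac{\theta_1-\theta_2}{N(u)(\xi_1-\xi_3)(\xi_1-\xi_4)}\cdot\frac1{t-\xi_1}\pmod p .$$
Here $\theta_1-\theta_2$ is a unit. The residue of $\xi_1$ lies in $\F_p$, as it is the only repeated root of $G$ modulo $p$. Hence $\Phi_p$ has the shape required in Lemma \ref{vdc}.

\emph{The primes dividing $d_1$.} Such a prime divides $d$ exactly once and does not divide $cq_1N(u)$. By Hensel's lemma, $\nu_0\equiv\theta_i\pmod p$ for some $\theta_i\in\Z_p$. Then $\xi_i\in\Z_p$ is a common root of $\nu_0-T$ and $G$ modulo $p$. Cancelling it gives
$$\Phi_p(t)=e\big(A_p(t)\overline{R_p(t)}/p\big)\qquad(p\nmid G(t)),$$
where $R_p\in\F_p[t]$ is a monic cubic and $\deg A_p\le2$. With the convention $\bar0=0$, we may use this formula for all $t$, at a cost of $O(1/y)$ in \eqref{model}.

Call $(R_p)_{p\mid d_1}$ the \emph{class} of $\ell$. There are at most $d_1^3$ classes. For the lines of one class, $\prod_{p\mid d_1}\Phi_p(t)=\chi_\ell(X(t))$, where
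$$X(t)=\big(\overline{R_p(t)}\,(1,t,t^2)\big)_{p\mid d_1}\in\Gamma=\prod_{p\mid d_1}\F_p^3,\qquad|\Gamma|\le y^{8r},$$
and $\chi_\ell$ is a character of $\Gamma$.

\emph{Comparison of lines.} Fix $s$ and a class. Put $J=\lceil y^{1/(12r)}\rceil$ and $k=12r(8r+1)$. Consider $J$ lines of the class such that each of their numbers $n$ has a prime factor dividing none of the others.

Take a product of $2k$ of the functions $\Psi_\ell$ or their conjugates, in which some line occurs exactly once. Let $p$ be the prime just singled out for that line. Every periodic factor of the product other than its $\Phi_p$ has period prime to $p$. These factors can be grouped into $O_r(1)$ functions with periods at most $y^{10}$. By Lemma \ref{vdc}, the hypothesis of Lemma \ref{remove} holds with $\tau\ll y^{-a}$, for some $a>0$ depending only on $r$. Choose $j$ with $aj\ge8r+1$. For one of the $J$ lines, \eqref{model} is then $O(y^{-1/(2jk)})$, and so it is less than $y^{-\eta_0}$ with $\eta_0=1/(3jk)$.

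The sunflower lemma of Erd\H os and Rado \cite{ER} states that among more than $w!(J-1)^w$ distinct sets of size $w$ there are $J$ whose pairwise intersections all coincide. Each of these $J$ sets has an element lying in none of the others. For fixed $s$, the sets of prime factors of $n$ are distinct and have size $w=12r$. So each class contains only $O(y)$ lines for which \eqref{model} exceeds $y^{-\eta_0}$ in absolute value. For each $s$ this makes $O(yd_1^3)=O(y^{8r-2})$ exceptions among at least $y^{8r-1}$ lines, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{level}}
We estimate the terms $m\le M^{1-\ve/2}$ trivially, and use a dyadic decomposition and partial summation for the rest. After renaming $M$ and $\ve$, it is enough to prove
\begin{equation}\label{A}
A:=\sum_{M<m\le M'}\frac{\rho_h(dm)}m\ll M^{-\eta}
\end{equation}
for $M'\le2M$, squarefree $d\le M^{2/3-\ve}$ and $1\le|h|\le dM^{1/2}$.

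Take an integer $r\ge\max(48,9/\ve)$, let $\eta_0$ be as in Proposition \ref{line}, and put $\ve_1=\eta_0/10^6$. We keep the notation of Section 3 and define $y$ by
$$Q=y^{\eta_0/1000},\qquad L=BS,\qquad L^4=MQ^{100}.$$
Then $M\le y^{4r+48}$, and so $d^3\le y^{8r-3}$.

Let $m_0\le Q$ and let $\nu_0$ be a root modulo $dm_0$. Define $F$ by \eqref{F} with $dm_0$ in place of $d$, and put
$$\varphi(\fa)=F(\fa)\one[M<m_0N\fa\le M'],\qquad A(m_0,\nu_0;u)=\sum_{(\fa,u)=1}\frac{\varphi(\fa)}{N\fa}.$$
We claim that
\begin{equation}\label{Au}
\E_{(u,v)\in\PP}|A(m_0,\nu_0;u)|\ll Q^{-1/25}.
\end{equation}

For $\alpha\ne0$ let $H(\alpha)=\sum_{\fa\mid\alpha}\varphi(\fa)$. If $\alpha=\ell(t)$, the complementary divisor $\fc=\alpha\fa^{-1}$ has norm $O(Q^{101})$. Summing Proposition \ref{line} over $\fc$, we obtain
\begin{equation}\label{H1}
\E_\ell\big|\E_tH(\ell(t))\big|\ll Q^{101}y^{-\eta_0}\ll Q^{-1}.
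\end{equation}

We now evaluate the same averages by Lemma \ref{sample}. Put
$$H^\sharp(\alpha)=\sum_\fa\frac{\varphi(\fa)}{N\fa}\sum_{\operatorname{ord}\psi\le Q}\psi(\alpha),$$
where $\psi$ runs over additive characters of $\OO/\fa$. Since $\fa$ is cyclic, the characters of a given order have a common kernel $\fr\mid\fa$, whose norm is that order. Their sum is a Ramanujan sum, and it is bounded by $N(\fr,\alpha)$. Hence the function $g=H-H^\sharp$, with $g(0)=0$, is bounded by $y^{o(1)}$ on $\BB(4L)$.

Let $a\le Q$ and $Z=LQ^{-13}$, so that $M^{1/4}/Z=Q^{-12}$. We have $N(\fa,a)\le a$ for cyclic $\fa$. So \eqref{count} gives
$$\E_{w\in\BB(Z)}H(\alpha+aw)=\sum_\fa\frac{\varphi(\fa)}{N\fa}\sum_{\psi^a=1}\psi(\alpha)+O(Q^{-11}),$$
the point $0$ contributing $O(M/Z^4)$. The same formula holds for $H^\sharp$, because a character of order at most $Q$ with $\psi^a\ne1$ has average $O(Q/Z)$. Thus $g$ satisfies \eqref{hyp}. Our lines have density at least $Q^{-1/100}$ in $\BB(B)^2\times[1,S]$. Lemma \ref{sample} and Cauchy's inequality now yield
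\begin{equation}\label{H2}
\E_\ell\big|\E_tg(\ell(t))\big|\ll Q^{-1/25}.
\end{equation}

The average of $\psi(tu+sv)$ over $t$ is $\psi(sv)$ if $u$ lies in the kernel $\fr$ of $\psi$, and it is $O(Q/S)$ otherwise. In the first case $sv$ is prime to $\fr$. Indeed, $N\fr\le Q$ is prime to $c_0ns$, whereas a common prime factor of $u$ and $v$ lies above a prime factor of $q(u,v)$. The Ramanujan sum at $sv$ is then the M\"obius function $\mu(\fr)$. Therefore
\begin{align*}
\E_tH^\sharp(\ell(t))&=\sum_\fa\frac{\varphi(\fa)}{N\fa}\sum_{\fr\mid(\fa,u),\ N\fr\le Q}\mu(\fr)+O(Q^3/S)\\
&=A(m_0,\nu_0;u)+O(y^{o(1)}/Q).
\end{align*}
Together with \eqref{H1} and \eqref{H2}, this proves \eqref{Au}.

It remains to remove the coprimality conditions. Fix $u$, and let $\nu$ be a root modulo $dm$. Let $m_0$ be the largest divisor of $m$ with this property: each prime $p\mid m_0$ either divides $d\Delta$, or the prime ideal attached to $\nu$ modulo $p$ divides $u$. Let $\nu_0$ be the residue of $\nu$ modulo $dm_0$. By the Chinese remainder theorem, the pairs $(m,\nu)$ that lead to a given $(m_0,\nu_0)$ correspond to the cyclic ideals $\fa$ that are prime to $u$ and have norm $m/m_0$ prime to $dm_0\Delta$. Their contribution to $A$ is $A(m_0,\nu_0;u)/m_0$.

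All prime factors of $m_0$ divide $d\Delta N(u)$. So the terms with $m_0>Q$ contribute at most
$$y^{o(1)}Q^{-1/2}\prod_{p\mid d\Delta N(u)}(1-p^{-1/2})^{-1}\le y^{o(1)}Q^{-1/2}.$$
Hence
$$|A|\le\sum_{m_0\le Q}\sum_{\nu_0}\frac{|A(m_0,\nu_0;u)|}{m_0}+y^{o(1)}Q^{-1/2}.$$
Averaging over $\PP$ and using \eqref{Au}, we get $A\ll y^{o(1)}Q^{-1/25}$. This proves \eqref{A} and Theorem \ref{level}.

\section{Proof of Theorem \ref{primes}}
Fix $h\ne0$, $0<\gamma<1/4$ and $\gamma<\beta<2/5$, and put $z=x^\gamma$. Call $m$ \emph{rough} if it has no prime factor below $z$. Let $|a_l|\le1$ be supported on $l=1$ and the primes in $[z,x^\beta]$. We shall prove that, for every $A$,
\begin{equation}\label{rough}
\sum_la_l\sum_{\substack{m\le x/l\\ m\ \mathrm{rough}}}\rho_h(lm)\ll\frac x{(\log x)^A}.
\end{equation}

We first pass from linear to bilinear sums, as in \cite{DFI}. Let $w=\exp(\sqrt{\log x})$ and $w/2\le P\le z$, and consider
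$$\Sigma=\sum_m\alpha_m\sum_{P<p\le2P,\ pm\le x}\beta_p\,\rho_h(pm),\qquad|\alpha_m|\le\tau_3(m),\quad|\beta_p|\le1 .$$
Group the roots modulo $pm$ by their residue modulo $m$, and apply Cauchy's inequality in $m$ and this residue. For $p_1\ne p_2$, two roots modulo $p_1m$ and $p_2m$ that agree modulo $m$ come from a unique root modulo $p_1p_2m$. Hence
$$|\Sigma|^2\ll\frac xP(\log x)^{O(1)}\bigg(x+\sum_{p_1\ne p_2}\Big|\sum_{m\le x/\max(p_1,p_2)}\rho_{h(p_2-p_1)}(p_1p_2m)\Big|\bigg).$$
Theorem \ref{level} applies to the inner sum, because $2\gamma<\frac23(1-\gamma)$. It gives
\begin{equation}\label{II}
\Sigma\ll xw^{-1/2}(\log x)^{O(1)} .
\end{equation}

The left side of \eqref{rough} equals $\sum_la_l\sum_k\mu(k)\sum_{m\le x/(kl)}\rho_h(klm)$, where $k$ is composed of primes below $z$. Write $P^+(k)$ for the largest prime factor of $k$, with $P^+(1)=1$. There are three cases.

If $P^+(k)<w$ and $k\le x^\ve$, with $\ve$ small, Theorem \ref{level} applies with $d=kl$, since $\beta<\frac23(1-\beta)$. It saves a power of $x$.

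If $P^+(k)<w$ and $k>x^\ve$, we estimate trivially and insert the factor $(k/x^\ve)^{1/\log w}$. The contribution is $\ll x\exp(-\ve\sqrt{\log x})(\log x)^{O(1)}$.

Otherwise $k=pk'$ with $w\le p<z$ and $P^+(k')<p$. We separate the variables by the identity
$$\one[P^+(k')<p]=\int_0^1e\big((p-P^+(k'))\xi\big)\sum_{1\le j\le z}e(-j\xi)\,d\xi,$$
in which the sum over $j$ has $L^1$ norm $O(\log x)$. We then take $k'lm$ as a single variable and apply \eqref{II} on dyadic ranges of $p$. This completes the proof of \eqref{rough}.

The field $K$ has no quadratic subfield. So for integers $h_1,h_2,h_3$, not all zero, the element $h_1\theta+h_2\theta^2+h_3\theta^3$ generates $K$. Its minimal polynomial satisfies our hypotheses. For large $x$, its roots modulo a rough $m$ are the numbers $h_1\nu+h_2\nu^2+h_3\nu^3$. Consequently \eqref{rough} remains true with $\rho_h(m)$ replaced by the sum of any fixed nontrivial character of $(\R/\Z)^3$ over the points $\mathbf x(\nu,m)$. The number of roots to rough moduli $m\le x$ is $\asymp x/\log x$. Part (i) follows from Weyl's criterion, on taking only $l=1$.

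For (ii), let $\gamma=1/4-\ve$ and $\beta=2/5-\ve$. We give each rough $m\le x$ the logarithmic weight
$$W(m)=1-\sum_{p\mid m,\ p\le x^\beta}\Big(1-\frac{2\log p}{\log x}\Big),$$
of the kind introduced by Richert \cite{Ri}. This weight is bounded. By \eqref{rough} and uniform approximation of $\phi$ by trigonometric polynomials,
\begin{equation}\label{weighted}
\sum_mW(m)\sum_\nu\phi(\mathbf x(\nu,m))=\Big(\int\phi\Big)\sum_mW(m)\rho_0(m)+o\Big(\frac x{\log x}\Big).
\end{equation}

The rough $m$ that are less than $x/\log^2x$, or are not squarefree, or have four prime factors, number $O(\ve x/\log x)$. For any other rough $m$, write the prime factors as $x^{a_i}$, so that $\sum a_i=1+o(1)$. Up to $o(1)$, the weight is as follows.
\begin{itemize}
\item For a prime, $W=1$.
\item For two primes, with smaller exponent $a$, we have $W=2a$ if $a\le\beta$ and $W=1$ otherwise.
\item For three primes, with largest exponent $c$, we have $W=0$ if $c\le\beta$ and $W=1-2c\ge-4\ve$ otherwise.
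\end{itemize}
Thus the sum over primes in (ii) is at most the left side of \eqref{weighted} plus $O_\phi(\ve x/\log x)$.

Since $\rho_0(p)$ has mean one, the prime ideal theorem and partial summation give $\sum_mW(m)\rho_0(m)=(C_0+O(\ve))x/\log x$, where
$$C_0=1+\int_{1/4}^{2/5}\frac{2\,da}{1-a}+\int_{2/5}^{1/2}\frac{da}{a(1-a)}+\int_{2/5}^{1/2}\frac{1-2c}c\int_{1/4}^{(1-c)/2}\frac{da}{a(1-c-a)}\,dc .$$
The first two integrals add up to $\log(75/32)<0.8518$. The last one equals
$$\int_{2/5}^{1/2}\frac{(1-2c)\log(3-4c)}{c(1-c)}\,dc\le\frac{25}3\int_{2/5}^{1/2}(1-2c)^2\,dc=\frac1{90}.$$
Hence $C_0<1.863$. Letting $x\to\infty$ and then $\ve\to0$ proves (ii).

\end{document}
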